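\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\bS}{\mathbf S}
\newcommand{\bB}{\mathbf B}
\newcommand{\bk}{\mathbf k}
\newcommand{\mom}{\mathbf m}
\newcommand{\dd}{\mathsf d}
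\newcommand{\mm}{\mathsf m}
\newcommand{\ext}{{\rm ext}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\curl}{curl}

\title[Non-uniqueness with a smooth force]{Non-uniqueness of Leray solutions of the Navier--Stokes equations with a smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Leray solutions of the three-dimensional Navier--Stokes equations are known to be non-unique for certain singular forces and certain singular initial velocities. We construct two suitable Leray solutions with zero initial velocity and the same \emph{smooth, compactly supported} force. They blow up at a single point of space-time, are smooth everywhere else, and separate immediately after the singularity. We first build a collapsing vortex, of the kind introduced by OpenAI, which passes through its singularity and spreads out again. We then show that the transient growth of perturbations of this vortex can be chained over infinitely many scales by a smooth change of the force.
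\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Leray~\cite{Leray} proved that the Navier--Stokes equations in $\R^3$,
\begin{equation}\label{NS}\tag{NS}
\cN(u,p):=\p_tu+u\cdot\nabla u-\Delta u+\nabla p=f,\qquad \div u=0,
\end{equation}
have a global weak solution for every initial velocity of finite energy. Hopf~\cite{Hopf} treated bounded domains. We use the following form of their notion of solution.

\begin{definition}
Let $u_0\in L^2$ be divergence free and $f\in L^1_tL^2_x$. A \emph{Leray--Hopf solution} on $\R^3\times(0,T)$ is a distributional solution $u\in C_{\rm w}([0,T];L^2)\cap L^2_t\dot H^1_x$ of \eqref{NS} such that $u(0)=u_0$ and, for all $t\in(0,T]$,
\begin{equation}\label{energy}
\tfrac12\|u(t)\|_{L^2}^2+\int_0^t\|\nabla u\|_{L^2}^2\,ds\le\tfrac12\|u_0\|_{L^2}^2+\int_0^t\!\!\int f\cdot u\,dx\,ds .
\end{equation}
It is \emph{suitable}~\cite{CKN} if $p\in L^{3/2}_{\rm loc}$ and, in distributions,
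\begin{equation}\label{local}
(\p_t-\Delta)\tfrac12|u|^2+|\nabla u|^2+\div\big[(\tfrac12|u|^2+p)u\big]\le f\cdot u .
\end{equation}
\end{definition}

Albritton, Bru\'e and Colombo~\cite{ABC} found two suitable Leray--Hopf solutions with $u_0=0$ and a common force $t^{-3/2}F(x/\sqrt t)$. Non-uniqueness has since been obtained with $f=0$ and unbounded $u_0$~\cite{HWY,HQSZ,CIJP}. In all these examples, the singularity at which the solutions separate is part of the data. If the data are smooth, weak--strong uniqueness prevents any separation until the flow has produced a singularity of its own. OpenAI~\cite{OAI} recently showed that such a singularity can form under a smooth force. This leaves the following question, pointed out in~\cite{DS}.

\emph{Do smooth data and a smooth force determine the Leray--Hopf solution after blow-up?} We show that they do not.

\begin{theorem}[Non-uniqueness]\label{main}
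There exist $T>1$, a force $f\in C_c^\infty(\R^3\times(0,\infty))$, and two distinct suitable Leray--Hopf solutions $u_+,u_-$ on $\R^3\times(0,T)$ with force $f$ and $u_0\equiv0$. Both are smooth away from the point $(x,t)=(0,1)$ and satisfy \eqref{energy} and \eqref{local} with equality.
\end{theorem}

When $u_0=0$, some force and at least one singular point are necessary. The same force admits a continuum of suitable solutions (Corollary~\ref{continuum}). Since $u_\pm$ vanish for $t\le1/2$, we can also start from any divergence-free $u_0\in C_c^\infty$, by first bringing it to rest with a smooth force.

\subsection{Strategy}
From now on the singular point is the origin of space-time, and the initial time is $-1$.

The first task is to construct a singular background $\bar u$ with smooth residual $\cN(\bar u,\bar p)$ on \emph{both} sides of the singular time. It is a slender vortex of radius $|t|^{1/2}$, length $|t|^{1/2-h}$ and speed $|t|^{-1/2-h}$, where $h>0$ is small. In Section~\ref{sec:profile} we find a self-similar axisymmetric profile which solves the equations to leading order, up to a radial stress. Wherever the stress is non-zero the profile is centrifugally unstable, and the stress is a positive combination of the momentum fluxes of growing waves. The Reynolds number $|t|^{-h}$ diverges, so such waves can be started by a force which vanishes to infinite order at the origin. In Section~\ref{sec:correction} we add them and remove the remaining errors to all orders.

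The second task is to find a non-zero solution with zero initial datum of
\begin{equation}\label{lin}
\p_tw=\Delta w+\bB_{\bar u+b}w\quad(t>0),\qquad \bB_vw:=-\bP\div(v\otimes w+w\otimes v).
\end{equation}
Here $\bP$ is the Leray projector, and $b$ is a perturbation of the background which vanishes to infinite order at $t=0$. Such a perturbation keeps the force smooth. We have no eigenfunction to work with, because each wave grows for a short time and is then destroyed by viscosity. However, its amplification exceeds every power of $1/t$. In Section~\ref{sec:linear} we use $b$ to pass a polynomially small fraction of an arbitrary perturbation to the next amplified direction. Iterating gives $w$. Finally, $\bar u+b\pm w$ solve \eqref{NS} with a common force, which we truncate in Section~\ref{sec:nonlinear}.

Let $\bS(t,s)$ be the solution operator of \eqref{lin} with $b=0$, acting on divergence-free fields in $L^2$. Theorem~\ref{main} is a time translate of part (C) of the next statement.

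\begin{theorem}[Non-uniqueness, refined]\label{refined}
There exist $h\in(0,1/100)$, a divergence-free field $\bar u$ and a pressure $\bar p$, smooth away from the origin and compactly supported in $B_1\times(-\frac12,\frac12)$, with the following properties.
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item $\cN(\bar u,\bar p)$ extends smoothly to the origin, and $\bar u\in C_tL^2_x\cap L^2_tH^1_x$. As $t\to0$ we have $\|\bar u(t)\|_{L^\infty}\asymp|t|^{-1/2-h}$, and each derivative of $\bar u$ is bounded by a power of $1/|t|$.
\item For every $N$ and all sufficiently small $\tau>0$,
\[
\sup_{\tau\le s\le t\le2\tau}\|\bS(t,s)\|\ge\tau^{-N}.
\]
\item There exist $T>0$, $f\in C_c^\infty(\R^3\times(-1,\infty))$, and smooth fields $v_\pm$ vanishing for $t\le0$, such that $u_\pm=\bar u+v_\pm$ are suitable Leray--Hopf solutions on $\R^3\times(-1,T)$ with zero datum and force $f$. They satisfy both energy equalities, and they do not coincide on any interval $(0,T')$.
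\end{enumerate}
\end{theorem}

\subsection{Comparison with existing literature}\

\emph{Non-uniqueness from singular data.} Jia and \v Sver\'ak~\cite{JS} proposed to derive non-uniqueness from the instability of a self-similar solution. This was carried out with a force in~\cite{ABC}. Hou, Wang and Yang~\cite{HWY} and Cadiot, Ionescu, Jia and Palasek~\cite{CIJP} did it without a force, by computer-assisted proofs. Hou, Qin, Song and Zhang~\cite{HQSZ} gave an analytic construction, in which a perturbation travels outward through an array of vortices. Outside the Leray--Hopf class, non-uniqueness from smooth data was already known~\cite{BV,CDP}.

\emph{Blow-up with a smooth force.} The use of a force to seed growth at ever smaller scales goes back to C\'ordoba and Mart\'inez-Zoroa, see~\cite{CMZ}. Sections~\ref{sec:profile} and~\ref{sec:correction} follow the method of OpenAI~\cite{OAI}. From that work come the anisotropic scaling, the five moments, the stress cone and its relaxation, the Bessel-type core, the slow removal of the axial flow, the heat-flow exterior, the pulses with their auxiliary fast variable, and the correction cycle. An exact unforced core is used in the simplified proof of Lei and Ren~\cite{LR}. Both constructions stop at the singular time. We need a different profile, defined in every direction of the $(z,t)$-plane, so we give complete proofs and use none of their theorems. The new ingredients are this two-sided profile and the argument of Section~\ref{sec:linear}.

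\emph{From linear to nonlinear non-uniqueness.} The observation that a solution of the linearized problem produces two solutions with the same force is due to Golovkin~\cite{Gol}. It was revived by Dolce and Mescolini~\cite{DM}. Passing a solution from mode to mode through small changes of the coefficients is in the spirit of classical counterexamples to unique continuation, such as~\cite{Miller}.

\emph{Open problems.} We do not prove non-uniqueness for smooth $u_0$ and $f=0$. Constantin, Ignatova and Vicol~\cite{CIV} show that the force cannot be dropped from the blow-up mechanism of~\cite{OAI}. According to~\cite{LR}, Alp\"oge and Buckmaster have announced an unforced blow-up of a different type. It would be interesting to know whether its continuation is unique.

\section{The background: from a relaxed to an admissible profile}\label{sec:profile}

\subsection{Preliminaries}
In this section we allow a viscosity $\nu\in(0,1]$ in $\cN$. Let $(r,\theta,z)$ be cylindrical coordinates and $y=r^2/2$. For $0\le h<1/100$ and $(z,t)\neq0$, define $q>0$, $\eta$, $\varphi\in[-\frac\pi2,\frac\pi2]$ and $X$ by
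\[
z=q^{1/2-h}\eta,\qquad t=q\sin\varphi,\qquad \eta^2=\cos\varphi,\qquad X=y/q.
\]
These functions are real analytic, and
\begin{equation}\label{coord}
q_t=\frac{\sin\varphi}{1-2h\eta^4},\qquad q\varphi_t=\frac{(1-2h)\eta^2}{1-2h\eta^4},\qquad(\tfrac12-h)z\varphi_z=-t\varphi_t .
\end{equation}
A function has \emph{degree} $d$ if it is $q^d$ times a function of $(X,\eta,\varphi)$. It is then determined by its values over the closed curve $\Sigma=\{q=1\}$, and estimates in this section are understood at $q=1$.

A \emph{profile} is a triple $(\Gamma,W,P)$ of degrees $-h$, $-\frac12-h$, $-1-2h$ with $\Omega:=\Gamma/2y>0$ and $P_y=\Omega^2$. Its \emph{moments} $\mom=(\psi,I,J,S,P)$ satisfy
\begin{equation}\label{moments}
\p_y\mom=\Big(W,\ \Gamma,\ W\Gamma,\ W^2-\frac{\Gamma^2}{4y},\ \frac{\Gamma^2}{4y^2}\Big),
\end{equation}
and the first four vanish at $y=0$. The associated velocity and material derivative are
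\[
U=-\frac{\psi_z}re_r+\frac\Gamma re_\theta+We_z,\qquad\cD=\p_t+W\p_z-\psi_z\p_y .
\]
We set
\[
A=\int_0^y\cD\Gamma=I_t+J_z-\psi_z\Gamma,\qquad B=\int_0^y(\cD W+P_z)=\psi_t+S_z+yP_z-\psi_zW,
\]
and define the shear $G$, the inertia $Q$ and the stress $R$ by
\begin{equation}\label{GQR}
G=\Big(2-\frac{2y\Gamma_y}\Gamma,\ -\frac{r^3W_y}\Gamma\Big),\qquad Q=-\frac{(A,rB)}{\nu\Gamma},\qquad R=\nu\Omega(Q-G).
\end{equation}
We identify $\R^2$ with the span of $e_\theta,e_z$, and write $v_\parallel=(v_\theta,v_z)$. A direct computation gives
\begin{equation}\label{leading}
\cN(U,P)_\parallel=-\Div R-\nu\p_z^2U_\parallel,\qquad \Div R:=\big(r^{-2}\p_r(r^2R_1),\ r^{-1}\p_r(rR_2)\big).
\end{equation}
The substitution $(y,\Gamma)\mapsto(\nu y,\nu^{1/2}\Gamma)$ changes the viscosity from $1$ to $\nu$ and preserves $G$ and $Q$.

A profile is recovered from $G$ by integrating \eqref{GQR} and \eqref{moments} in $X$. By contrast, $Q$ depends only on $X,\Gamma,W,\mom$ and the first derivatives of $\mom$ along $\Sigma$. Thus $G$ can be changed on thin layers with little effect on $Q$. The \emph{relaxed} and the \emph{admissible} shears are
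\begin{align*}
\cR(Q)&=\{G:\ Q\cdot G>\max(|G|^2,2G_1),\ (Q\wedge G)^2<2G_1|Q-G|^2\},\\
\cA(Q)&=\{G\in\cR(Q):\ |G|^2>2G_1\}.
\end{align*}
Both conditions are open in $(Q,G)$. With $\hat R=R/|R|$, admissibility means that $R\ne0$ and
\begin{equation}\label{cone}
\hat R\cdot G>0,\qquad(\hat R\wedge G)^2<2G_1<|G|^2 .
\end{equation}

\begin{lemma}\label{geometry}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $|G|^2\le2G_1<Q\cdot G$, then $G\in\cR(Q)$.
\item If $Q=Q_1(1,\xi)$ and
\begin{equation}\label{inv}
G_1+G_2\xi>0,\qquad G_2^2-2G_1G_2\xi+G_1(G_1-2)\xi^2<2G_1,
\end{equation}
then $G\in\cR(Q)$ for large $Q_1$, locally uniformly in $(G,\xi)$.
\item $\cA(Q)$ is connected. Every $G\in\cR(Q)$ lies in its convex hull, and the ray through $G$ meets $\cA(Q)$ in a non-empty interval.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $(Q-G)\cdot G>0$, so $(Q\wedge G)^2<|Q-G|^2|G|^2$. For (b), compare the leading powers of $Q_1$. For (c), write $G=se$ with $|e|=1$. The conditions defining $\cR(Q)$ become
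\[
Q\cdot e>2e_1>0,\qquad 0<s<Q\cdot e,\qquad(s-2e_1)(Q\wedge e)^2<2e_1(Q\cdot e-s)^2 .
\]
The first defines an arc of directions, the intersection of two half-circles. For $e$ in this arc, the others define an interval $(0,s^*)$ with $s^*>2e_1$, and $\cA(Q)$ corresponds to $(2e_1,s^*)$. Hence the open set $\cA(Q)$ is connected. One end of the arc has $e_1=0$, so $0\in\overline{\cA(Q)}$. The open convex hull of $\cA(Q)$ therefore contains every $se$ with $0<s<s^*$.
\end{proof}

We also use the loop lemma of convex integration, see \cite[\S2.4]{Gromov} and~\cite{MDN}.

\begin{lemma}\label{loops}
Let $Z$ be a compact annulus, $O\subset Z\times\R^2$ open, and $g,\beta:Z\to\R^2$ smooth with $g=\beta$ near $\p Z$. Suppose that, for each $x$, we have $\beta(x)\in O_x$ and $g(x)$ lies in the convex hull of the component of $O_x$ containing $\beta(x)$. Then there is a smooth family of $1$-periodic loops in $O_x$ with mean $g(x)$, which are constant loops for $x$ near $\p Z$.
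\end{lemma}

\subsection{Exact solutions near the axis and near infinity}
Let $V=-\psi_z/2y$, and consider
\begin{equation}\label{coreeq}
\begin{aligned}
(2y\p_y^2+4\p_y)\Omega&=\cD\Omega+2V\Omega-e\Omega_{zz},\\
(2y\p_y^2+2\p_y)W&=\cD W+P_z-eW_{zz},\\
P_y&=\Omega^2-e(\cD V+V^2+W_{yz}-eV_{zz}).
\end{aligned}
\end{equation}
For $e=1$ this is the unforced axisymmetric system with $\nu=1$. For $e=0$ it says that $P_y=\Omega^2$ and $R=0$.

\begin{lemma}[Core]\label{core}
Let $\Omega_0,W_0,P_0$ be real functions of $(z,t)$ of degrees $-1-h$, $-\frac12-h$, $-1-2h$, which extend holomorphically, with bound $C_0$, to a complex neighborhood $O$ of $\Sigma$. There is $X_0>0$ such that the power series solutions of \eqref{coreeq} for $e=0,1$ with these values at $y=0$ converge for $X\le X_0$, $q\le1$. The solution for $e=0$ has the degrees of its data. The other differs from it by a correction which is smaller by a factor $q^{2h}$, together with all derivatives $q\p_y$, $q^{1/2-h}\p_z$, $q\p_t$. The bounds and $X_0$ depend only on $C_0$ and $O$.
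\end{lemma}

\begin{proof}
Let $|f|_j=\sup_Od^j|f|$, where $d$ is the distance to $\p O$, truncated at $1$. Cauchy's estimate gives $|\p f|_{j+1}\le C(j+1)|f|_j$. For the coefficients of $y^n$, put
\[
a_n=|\Omega_n|_{2n}+|W_n|_{2n}+|P_n|_{2n+1}/(n+1).
\]
Then $|V_n|_{2n+1}\les a_n$. The equations determine $2(n+1)(n+2)\Omega_{n+1}$, $2(n+1)^2W_{n+1}$ and then $(n+1)P_{n+1}$. For complex $|e|\le1$ they give $a_{n+1}\le C(a_n+\sum_{i+j=n}a_ia_j)$. Comparison with the Catalan numbers yields $a_n\le C_1^{n+1}$. The sum is holomorphic in $e$. Finally, rescaling from scale $q$ to scale $1$ replaces $e$ by $q^{2h}e$.
\end{proof}

For the exterior, given $M>0$, let
\[
I^\ext(y,t)=C\operatorname{Re}\int_0^{e^{i\pi/4}\infty}e^{-v}v^h(y-2\nu tv)^{1-h}\,dv,
\]
with $C$ chosen so that $I^\ext(y,0)=\frac M{1-h}y^{1-h}$. This is $y^{1-h}$ times a smooth function of $\nu t/y\in\R$. It solves
\begin{equation}\label{heat}
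I_t=\nu(2yI_{yy}-2I_y),
\end{equation}
because on the integrand the difference of the two sides is $2\nu(1-h)\p_v[e^{-v}v^{1+h}(y-2\nu tv)^{-h}]$. Hence $r^{-1}I^\ext_ye_\theta$, with pressure $P^\ext=-\int_y^\infty(I^\ext_y/2y)^2$, is an unforced solution for $r>0$ and all $t\in\R$.

\subsection{An inviscid profile}
Let $W_0=z(1-\sin\varphi)/q$, and let $\cD_0$ be the operator $\cD$ for $\psi=yW_0$. At $h=0$, \eqref{coord} gives
\[
q\cD_0\log X=-1-2\sin\varphi\cos^2\varphi<-\tfrac15,\qquad q\cD_0\varphi=\eta^2\big(1-2\sin\varphi(1-\sin\varphi)\big)\ge\tfrac12\eta^2 .
\]
For small $h$ we therefore have, with $\mathsf a$ positive and analytic,
\begin{equation}\label{D0}
q\cD_0\log X\le-\tfrac15,\qquad q\cD_0\varphi=\eta^2\mathsf a(\varphi),\qquad|q\cD_0\log q^{-h}|\le\tfrac1{100}.
\end{equation}

\begin{lemma}\label{inviscid}
For some $M>0$ and all small $h>0$ there is a profile, smooth for $X>0$, such that:
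\begin{enumerate}[label=(\alph*),leftmargin=*]
\item for $X\le\frac12$, $\Gamma=Cq^{-h}X^{3/4}e^{-30\varphi}$ and $W=W_0$, and $P|_{y=0}$ is smooth and even in $z$;
\item for $X\ge\frac14$, $A<0$ and \eqref{inv} holds with $\xi=rB/A$;
\item for large $X$, $\psi=J=0$ and $I=\frac M{1-h}y^{1-h}\exp(-\varphi e^{-X^h})$, and $S,P\to0$ as $X\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We always take $P=-\int_y^\infty\Omega^2$.

\textbf{1. The limit $h=0$.} Fix a smooth $F(X)>0$ which is a multiple of $X^{3/4}$ for $X\le\frac12$, equals $1$ for $X\ge1$, and satisfies $0\le XF'/F\le\frac34$. For small $\delta>0$, let $k(X)$ be smooth and non-increasing, with $k=1$ on $[0,1]$, $k=0$ beyond some $X_*\ge2$, and
\[
|Xk'|+|X^2k''|\le\delta/(1+\log X)\qquad(X\ge1).
\]
A slowly varying function of $\log(1+\log X)$ will do. Set $\Gamma=MFe^{-30\varphi}$ and $\psi=kyW_0$. Then $W=(Xk)'W_0$ with $-\delta\le(Xk)'\le1$, and
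\[
q\cD\log\Gamma\le-\tfrac15XF'/F-15\eta^2 .
\]
Hence $A<0$. For $X\le1$ we have $G_2=0$ and $\frac12\le G_1\le2$, so \eqref{inv} holds.

For $X\ge1$ we have $G_1=2$. By parity in $z$, $|P_z|\les M^2|\eta|/(1+X)$ and $|\int_0^y\cD W|\le C_k|\eta|$. If $M$ is large in terms of $k$, it follows that
\[
-A\gtrsim M(1+\eta^2X),\qquad|B|\les M^2|\eta|(1+\log X),\qquad|G_2|\les\frac{\delta|\eta|X^{1/2}}{M(1+\log X)},
\]
with constants independent of $\delta$ and $M$. Thus $|G_2\xi|\les\delta$. Fix $\delta$ so that $|G_2\xi|\le\frac12$, and then $M$ so that also $|G_2|\le1$. This gives \eqref{inv}. From now on, constants may depend on $k$ and $M$, but not on $h$.

\textbf{2. Definition for $h>0$.} Fix $m\in C_c^\infty((1,29);[0,1])$ with $m=1$ near $15$ and $|m'|\le\frac1{10}$. Let $\chi_*$ be smooth on $\R$, with $\chi_*'<0$, $\chi_*(0)=30$, and $\chi_*(\ell)=\exp(-e^\ell)$ for large $\ell$. Define $c_*(\varphi)>0$ by
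\begin{equation}\label{cstar}
\int_0^\infty\big(c_*^2\,m(\chi_*)^2-\tfrac12\big)e^{-2\ell-2\varphi\chi_*}\,d\ell=0 .
\end{equation}
If $\chi_*\to15$ locally uniformly on $(0,\infty)$, then $c_*\to2^{-1/2}$ in $C^1$. So we can fix $\chi_*$ with $c_*\le\frac34$ and $|c_*'|\le\frac1{10}$. Choose $0<\ell_1<\ell_2<\ell_3$ such that $m\circ\chi_*$ is supported in $(\ell_1,\ell_2)$, while $\chi_*=\exp(-e^\ell)$ and $|\chi_*'|\le\frac1{10}$ for $\ell\ge\ell_3$. Put
\[
X_i=e^{\ell_i/h},\qquad\chi=\chi_*(h\log X),\qquad\lambda=-X\p_X\chi>0,\qquad I^\circ=\tfrac M{1-h}y^{1-h}e^{-\varphi\chi}.
\]
The point of this choice is that $I^\circ$ decreases in time on all of $\Sigma$:
\begin{equation}\label{omega}
qI^\circ_t=-\omega I^\circ,\qquad\omega=\frac{(1-2h)\chi\eta^2+\lambda\varphi\sin\varphi}{1-2h\eta^4}.
\end{equation}
Note that $\eta^2+\varphi\sin\varphi\ge1$. For $1\le X\le2X_3$ we have $\omega\asymp\eta^2+h$ and $|X\p_X\omega|\les h\omega$. For $X\ge X_3$ we have $\omega\ge h\chi$.

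Let $\vartheta$ be a cutoff which passes from $1$ to $0$ inside $(1,2)$. Define
\[
\Gamma=\vartheta(X)MFq^{-h}e^{-30\varphi}+(1-\vartheta(X))I^\circ_y\qquad(X\le X_3).
\]
On $[2,X_3]$ the difference $I_1=I-I^\circ$ is a bounded function of $(z,t)$. For $X\ge X_3$ we define $\Gamma$ by $I=I^\circ+I_1\vartheta(X/X_3)$. Thus $\Gamma$ is even in $z$. Finally, set
\[
\psi=kyW_0+\mu\,rI^\circ/y+d\,\vartheta'(X/X_3),\qquad\mu=c\,m(\chi),
\]
where $c(z,t)$ and $d(z,t)$ have degrees $0$ and $\frac12-h$. The three terms have disjoint supports.

\textbf{3. The moments.} On $[X_3,2X_3]$ we have $y\Gamma_y/\Gamma=-h+\varphi\lambda+O(h^2)\le-h/2$. So the equation $J(\infty)=-\int\psi\Gamma_y=0$ determines $d$ as an affine function of $c$, with coefficients $O(X_2^{1/2}/h)$ in $C^2(\Sigma)$. This is $O(h^\infty X_3^{1/2})$. On $[X_1,2X_3]$ we get $W=(\mu+O(h))\Gamma/r$. In the variable $\ell=h\log X$, the equation $2hM^{-2}S(\infty)=0$ is therefore the quadratic equation \eqref{cstar} for $c$, with coefficients perturbed by $O(h)$ in $C^2(\Sigma)$. It has a smooth solution $c=c_*(\varphi)+O(h)$. This proves (a) and (c).

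\textbf{4. The inequalities.} On $[\frac14,X_*]$, (b) follows from Step 1 by continuity in $h$.

On $[X_*,X_1]$ we have $\psi=0$, $G=(2+O(h),0)$ and $-A_y=\p_y(\omega I^\circ)\asymp\eta^2+h$. Hence $-A\gtrsim1+(\eta^2+h)X$. By parity, $|B|\les|\eta|\log X$. Consequently
\[
h\xi^2\les\frac{h\log^2X}{1+hX}=o(1)
\]
uniformly as $h\to0$, which gives \eqref{inv}.

On $[X_1,2X_3]$ we have $G=(2,\mu)+O(h)$ and
\[
A=-\omega I^\circ+O(h^\infty X),\qquad rB=2(\mu_t-\mu\omega)I^\circ+O(h^\infty X).
\]
So $A<0$ and $\xi=2\mu-2\mu_t/\omega+o(1)$. The time derivative of a function of $(z,t)$ of degree $0$ vanishes at $z=0$. Hence $c_t=c_*'\varphi_t+O(h|\eta|)$, and $h|\eta|=o(\omega)$. On the support of $m(\chi)$ we have $\chi\ge1$, so that $\varphi_t\le\omega$ and $|\chi_t|\le\omega$. Thus $|\mu_t|\le\omega/4$. Since $0\le\mu\le1$, we obtain $\mu\xi\ge-\frac12+o(1)$ and $\mu^2-4\mu\xi\le3+o(1)$. As $\xi$ is bounded, \eqref{inv} follows.

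For $X\ge2X_3$ we have $G=(2+O(h),0)$, $A=-\omega I^\circ$ and $B=S_z+yP_z$. Integrating $|\p_z\Gamma^2|\les\chi$ from infinity gives $|B|\les\chi/h$. Hence $|\xi|\les h^{-2}X^{h-1/2}=o(1)$, and \eqref{inv} holds again.
\end{proof}

\subsection{Main result}
We now fix $h$. Given $X_a,c>0$, define for $X>X_a$
\[
\dd=1+(X-X_a)^{-1}+cX^h,\qquad\zeta=e^{-\dd}.
\]
We write $f=\mathcal O(\zeta)$ if $f$ and each of its derivatives are bounded by $C\dd^C\zeta$ for some $C$.

\begin{proposition}[Admissible profile]\label{profile}
For $\nu=1$ there are $X_a,c>0$ and a smooth profile with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For $X\le X_a$ it is a solution from Lemma~\ref{core} with $e=0$ and $X_0\ge2X_a$. On $(X_a,2X_a)$ it differs from that solution by $\mathcal O(\zeta)$.
\item For large $X$ we have $\psi=0$, and $I-I^\ext$ and $P-P^\ext$ are $\mathcal O(\zeta)$, for a suitable amplitude of $I^\ext$.
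\item For $X>X_a$ we have $R=\mathcal O(\zeta)$ and $|R|\gtrsim\dd^{-C}\zeta$. The pair $(G,\hat R)$ stays in a compact subset of the set \eqref{cone}.
\item There are a compact interval $\mathcal P\subset(2X_a,\infty)$ and five smooth variations of $(\Gamma,W)$ supported in $\{X\in\mathcal P\}$, on whose span the differential of $\int_{\mathcal P}\p_y\mom\,dy$ is invertible at every point of $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
We modify the profile of Lemma~\ref{inviscid} for small $\nu$, and rescale to $\nu=1$ at the end.

\textbf{1. The exterior.} For large $X$, let $\psi=J=0$ and
\begin{equation}\label{far}
I=I^\ext+\tfrac M{1-h}y^{1-h}(e^{-\varphi\chi}-1),\qquad\chi=e^{-X^h}.
\end{equation}
Define $S$ and $P$ by integrating \eqref{moments} from infinity, and $A,B$ by their expressions in the moments. By \eqref{heat} and \eqref{omega},
\[
r^2R_1=\omega I^\circ+O(X^h\chi),\qquad rR_2=-B=O(\chi).
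\]
Thus $\hat R\to(1,0)$ and $G\to(2+2h,0)$ as $X\to\infty$, uniformly in $\nu$. So (ii) and (iii) hold for $X\ge X_4/2$ if $X_4$ is large.

Let $\mathcal P=[X_4,2X_4]$. Where $W=0$, the differential in (iv) tests the variation of $W$ against $1,\Gamma$, and that of $\Gamma$ against multiples of $1,\Gamma/y,\Gamma/y^2$. Both families are linearly independent for $\Gamma=My^{-h}$. Hence (iv) holds, for large $X_4$, for all profiles near the inviscid one.

By Lemma~\ref{geometry}(b) there is a tolerance, independent of small $\nu$, with the following property. If $\Gamma,W,\mom$ are within this tolerance of their inviscid values in $C^1([\frac14,2X_4]\times\Sigma)$, then $G\in\cR(Q)$ there, and $G\in\cA(Q)$ for $X\ge X_4/2$. All perturbations on this interval will be small compared with the tolerance.

\textbf{2. The core.} In Steps 2--4 we use the variables with viscosity one. In them, the inviscid profile near the axis is $\Gamma=C\nu^{1/4}q^{-h}X^{3/4}e^{-30\varphi}$.

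For the inviscid profile, $\cD_0W_0+P_z|_{y=0}$ is odd in $z$. Add a small positive multiple of $\eta q^{-1-2h}$ to $P|_{y=0}$ and approximate in $C^1(\Sigma)$. We obtain an analytic $P_0$, as close to $P|_{y=0}$ as we wish, and $\eta_0>0$, such that
\begin{equation}\label{push}
\cD_0W_0+\p_zP_0>0\qquad\text{for }|\eta|\le2\eta_0 .
\end{equation}
Let $\varkappa=\eta^2/(\eta^2+\eta_0^2/10)$, so that $\varkappa>\frac9{10}$ for $|\eta|\ge\eta_0$. By \eqref{D0} there is an analytic $\phi(\varphi)$ with $q\cD_0\phi=-\varkappa$. Apply Lemma~\ref{core} with $e=0$ to $W_0$, $P_0$ and
\[
\Omega_0=\nu^{1/4}q^{-1-h}e^{\Lambda\phi}.
\]
We take $\Lambda$ large, and then $\nu$ small in terms of $\Lambda$. In particular $|\Omega_0|\le1$ on $O$, so $X_0$ and the bounds of the lemma do not depend on $\Lambda$ or $\nu$. Put $X_a=4/\Lambda$. For $X\le X_a$, the functions $W-W_0$ and $yW_y$ are $O(1/\Lambda)$ in $C^1(\Sigma)$.

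The quotient $\tilde\Omega=\Omega/\Omega_0$ solves the first equation in \eqref{coreeq} with the extra term $(\cD\log\Omega_0)\tilde\Omega$. The norms $b_n=|\tilde\Omega_n|_{2n}$ of its coefficients satisfy
\[
b_{n+1}\le C\Big(1+\frac\Lambda{(n+1)^2}\Big)\sum_{i+j=n}C_1^ib_j,\qquad\text{so}\qquad\Lambda^{-n}b_n\le\prod_{j=1}^nC_2\big(\Lambda^{-1}+j^{-2}\big).
\]
We may therefore let $\Lambda\to\infty$ termwise in the variable $Y=\Lambda X$. The limit solves $(2Y\p_Y^2+4\p_Y)\tilde\Omega=-\varkappa\tilde\Omega$. Hence, with all derivatives for bounded $Y$,
\begin{equation}\label{bessel}
\tilde\Omega\to2J_1(\varrho)/\varrho,\qquad\varrho=\sqrt{2\varkappa Y},
\end{equation}
where $J_0,J_1$ denote Bessel functions. For $Y\le4$ we have $\varrho<2.9$, so the limit is positive. If $Y=4$ and $|\eta|\ge\eta_0$, then $\varrho>2.6$, so $(\varrho J_1)'=\varrho J_0<0$. Since $Q=G$ in the core,
\begin{equation}\label{edge}
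Q_1=G_1>2\qquad\text{for }X=X_a,\ |\eta|\ge\eta_0 .
\end{equation}
Let $H=\Lambda\phi+\log\tilde\Omega$. The first derivatives of $\phi$ and of the limit in \eqref{bessel} are $O(|\eta|)$, and $\varkappa\gtrsim\eta^2$. So for $X\le X_a$, as $\Lambda\to\infty$,
\begin{equation}\label{DH}
q\cD H=-\Lambda\varkappa+O(|\eta|)+o(1)\le-\tfrac9{10}\Lambda\varkappa+o(1).
\end{equation}

\textbf{3. A bridge to the inviscid profile.} For $X\ge X_a$, set
\[
\Gamma=\nu^{1/4}q^{-h}X^{3/4}\exp\big((1-\vartheta)H_a+\vartheta H_b\big).
\]
Here $H_a=H|_{X=X_a}+{\rm const}$ makes $\Gamma$ continuous at $X_a$, and $H_b=-30\varphi+{\rm const}$ corresponds to the inviscid profile. The new cutoff $\vartheta(X)$ vanishes for $X\le50$. It then rises to $1$, on an interval independent of $\nu$, so slowly that $\alpha=y\Gamma_y/\Gamma\in[\frac58,\frac78]$. We continue $W$ by prescribing a smooth $G_2\in[-\frac14,0]$. It equals $-\frac14$ on $\{|\eta|\le\eta_0,\ X\le45\}$ and is supported in $\{|\eta|<2\eta_0,\ X<50\}$. This changes $W$ by $O_\Lambda(\nu^{1/4})$. So $W-W_0$ remains $O(1/\Lambda)$, and \eqref{DH} holds for $H_a$.

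By \eqref{D0}, both in the core and on the bridge,
\[
\gamma:=-q\cD\log\Gamma\ge\tfrac1{10}+\tfrac9{10}(1-\vartheta)\Lambda\varkappa,\qquad X\p_XQ_1=\gamma X-\alpha Q_1 .
\]
Thus $Q_1>0$. In the core this gives $G_1>0$, so $\alpha<1$ throughout and $Q_1\ge X/20$. For $|\eta|\ge\eta_0$ and $X_a\le X\le50$ we have $\gamma X>3$, so the inequality $Q_1>2$ in \eqref{edge} persists. Hence $Q_1\le2$ is possible on the bridge only where $G_2=-\frac14$. Moreover, \eqref{push} gives $B\gtrsim X$, and so $Q_2\le-c_\Lambda\nu^{-1/4}$, on $\{|\eta|\le2\eta_0,\ X_a\le X\le50\}$. Since $\frac14\le G_1\le\frac34$ on the bridge, we conclude that
\begin{equation}\label{disc}
|G|^2<2G_1<Q\cdot G
\end{equation}
there. The bound on $Q_2$ and \eqref{edge} also show that the shear $G^c$ of the core satisfies
\begin{equation}\label{coreunstable}
|G^c|^2>2G^c_1>0\qquad\text{at }X=X_a .
\end{equation}

In the original variables, we use the bridge up to $X=\frac14$, cut off $W-W_0$ on $[\frac14,\frac12]$, and continue with the inviscid $\Gamma,W$ up to $2X_4$. On $[\frac14,2X_4]$, the errors in $\Gamma,W,\mom$ are $O(\|P_0-P|_{y=0}\|_{C^1}+1/\Lambda)+o_{\nu\to0}(1)$. So the resulting shear $G^b$ lies in $\cR(Q)$ from the edge of the core to the end of $\mathcal P$.

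\textbf{4. The edge of the core.} We remove the jump of the shear at $X_a$. Fix $\kappa_*>0$ so small that $\kappa_*G^c$ satisfies \eqref{disc} at $X_a$. On a thin layer $[X_a,X_a+2\delta]$, prescribe $G=\kappa_1G^c+\kappa_2G^b$ with smooth $\kappa_i(X)$ as follows.

On the first half, $\kappa_2=0$, and $\kappa_1$ decreases from $1$ to $\kappa_*$, with $1-\kappa_1=e^{-1/(X-X_a)}$ near $X_a$. There $\Gamma,W,\mom$ and their derivatives along $\Sigma$ differ from the core values by $O(\int_{X_a}^X(1-\kappa_1))$. Hence
\[
Q-G=(1-\kappa_1)\big(G^c+O(X-X_a)\big).
\]
By \eqref{coreunstable}, $G\in\cR(Q)$ for small $\delta$, and (i) and (iii) hold near $X_a$.

On the second half, $(\kappa_1,\kappa_2)$ moves along the segment from $(\kappa_*,0)$ to $(0,1)$. Here $Q$ is within $O(\delta)$ of its value at $X_a$, and \eqref{disc} is convex in $G$. So again $G\in\cR(Q)$. Beyond the layer we keep $G=G^b$, and $Q$ changes only by $O(\delta)$.

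\textbf{5. Oscillation and matching.} Return to the original variables. Now $G\in\cR(Q)$ on a compact annulus $Z=[X',\frac34X_4]\times\Sigma$, where $X'$ is close to the edge of the core, and $G\in\cA(Q)$ near $\p Z$. By Lemma~\ref{geometry}(c) and a partition of unity, some smooth positive multiple $\beta$ of $G$ lies in $\cA(Q)$ and equals $G$ near $\p Z$. Lemma~\ref{loops} gives loops $s\mapsto\mathcal G(X,\cdot,s)$ in $\cA(Q)$ with mean $G$. We replace $G$ by $\mathcal G(X,\cdot,NX)$. This changes $\Gamma,W,\mom$ and their derivatives along $\Sigma$, and hence $Q$, by $O(1/N)$. For large $N$ the new shear is admissible.

On $\mathcal P$, both this profile and \eqref{far} are close to the inviscid one. We join them with a cutoff. By (iv) and the implicit function theorem, a combination of the five variations, with coefficients small in $C^1(\Sigma)$, makes all five moments agree with those of Step 1 at $2X_4$. The profile and its stress are then those of Step 1 for $X\ge2X_4$.
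\end{proof}

\section{The background: from the profile to the Navier--Stokes equations}\label{sec:correction}

In this section we prove parts (A) and (B) of Theorem~\ref{refined}. The symbols $U,P,\Omega,W,G,R$ refer to Proposition~\ref{profile}. We work on $\{0<q<q_0\}$ with $q_0$ small.

\subsection{Functional setting}
Let
\[
\eps=q^h,\qquad L=\exp\sqrt{|\log q|},\qquad\kappa=\tfrac18,\qquad\beta=2+2h-2h\kappa .
\]
Thus $L$ is larger than any power of $|\log q|$ and smaller than any power of $1/\eps$.

Our fields depend on an auxiliary variable $\sigma\in\R/\mathbb Z$, and we evaluate them at $\sigma=t+r^\beta$ at the end. Accordingly, in $\cN$, $\nabla$, $\div$ and $\curl$ we replace $\p_t$ by $\p_t+\p_\sigma$, and $\p_r$ by
\[
D_r=\p_r+\beta r^{\beta-1}\p_\sigma .
\]
Let $q_j=2^{-j}$ and $L_j=L(q_j)$ for large $j$, and let $\varpi_j\asymp q_j^{1+h}L_j^2$ be a power of $2$. At each $(z,t)$, we require all functions to have the period $\max\{\varpi_j:q_j/2\le q\le2q_j\}$ in $\sigma$. Every operation below is local in $(z,t)$ and preserves this property. Vectors are identified with their cylindrical components, and $\av\cdot$ is the average in $\theta$ and $\sigma$.

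In estimates we measure lengths in units of $q^{1/2}$ and times in units of $q^{1+h}$. The viscosity is then $\eps$. A function of $(r,z,t,\sigma)$ belongs to $\cS^\alpha$ if, in these units, on $\{X>X_a\}$,
\[
|\bar\p^jf|\le C_j\eps^\alpha(L\dd)^{C_j}\quad\text{for all }j,\qquad\bar\p=(q^{1/2}\p_r,\ q^{1/2-h}\p_z,\ q\p_t,\ q^{1+h}\p_\sigma).
\]
We call $\alpha$ the \emph{order}. Let $\cM^\alpha=\zeta\cS^\alpha$, with elements extended by zero to $X\le X_a$. The operators $\p_r,\p_\sigma$ preserve the order, $\p_z,\p_t$ raise it by $1$, and $D_r$ lowers it by $\kappa$. We have $U_\parallel\in\cS^0$, $U_r\in\cS^1$ and $R\in\cM^1$. A function is \emph{flat} if all its derivatives are $O(q^N(1+X)^{-N})$ for all $N$. \emph{Identities for residuals and fluxes are understood modulo flat functions.}

We use three primitives. If $f\in\cM^\alpha$ is independent of $\sigma$ and $\int_0^\infty f\,dr=0$, then $\int_0^rf\in\cM^\alpha$; to see this, integrate from the nearer end. On functions with $\av f=0$, the primitive $\p_\sigma^{-1}$ with zero average preserves $\cM^\alpha$. On these functions $\mathsf T=(\beta r^{\beta-1}\p_\sigma)^{-1}$ raises the order by $\kappa$, so $\mathsf I=\mathsf T\sum_{j=0}^7(-\p_r\mathsf T)^j$ satisfies
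\begin{equation}\label{fastinverse}
\mathsf If\in\cM^{\alpha+\kappa},\qquad D_r\mathsf If-f\in\cM^{\alpha+1}.
\end{equation}

\subsection{Pulses}
Take a dyadic partition of unity in $q$, subordinate to the intervals $[q_j/2,2q_j]$. Subdivide its $j$-th piece into boxes in $(r,z,t)$ with sides $L_j^{-4}(q_j^{1/2},q_j^{1/2-h},q_j)$. Normalize the resulting functions $\chi$ by $\sum\chi^2=1$, and keep only those whose support meets $\{\dd\le\log^2q\}$. We call their supports \emph{cells}. Then $\sum\chi^2f=f$ modulo flat functions for $f\in\cM^\alpha$. On a cell $\dd=L^{o(1)}$, so $r,\Omega,G,\hat R$ have relative oscillation $O(L^{-3})$. A star denotes the value at a fixed point of the cell.

Each cell carries three \emph{labels} $\gamma$: one with sign $+$, one with sign $-$, and a spare one with sign $+$. Each cell meets a bounded number of others. We can therefore assign to the labels odd primes $p_\gamma$ from a finite set, so that different labels with intersecting cells receive different primes. The \emph{support of $\gamma$} consists of the points over its cell at which, for some integer $i$,
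\[
s:=\sigma-\varpi_j(i+1/p_\gamma)\in[-\ell,\ell],\qquad\ell:=L_j/\Omega_* .
\]
These supports are pairwise disjoint. Indeed, the periods of intersecting cells have bounded ratios $2^a$, we have $2^a/p-1/p'\notin\mathbb Z$ for $a\ge0$ and distinct odd primes, and $\ell/\varpi_j\to0$.

Fix a label. By Proposition~\ref{profile}(iii) we may set
\[
N=\frac{G_*}{|G_*|},\qquad c_0^2=\frac{|G_*|-2N_1}{2N_1}\asymp1,\qquad\lambda_*=2\Omega_*N_1c_0,\qquad k_*^2=\frac{\lambda_*}{(1+\varsigma_0^2)^{3/2}},
\]
where $\varsigma_0\ge2$ is a large constant, the same for all labels. Choose an integer $m\ne0$ and a real $k_z$ with
\[
(m/r_*,k_z)=k_*\Big(N^\perp\pm\frac N{L_j|G_*|}\Big)+O(1/r_*).
\]
With $\omega=m\Omega+k_zW$, define the phase and the wave vector by
\[
\Phi=m\theta+k_zz\pm k_*\varsigma_0r-s\omega+\int_{r_*}^r\omega\,d(r^\beta),\qquad\bk=(\pm k_*\varsigma_0-s\p_r\omega,\ m/r,\ k_z).
\]
The integral is chosen so that $D_r\Phi=\bk_r$. On the support of the label, $\omega$ and $\bk$ have order $-\frac12$, and
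\begin{equation}\label{eikonal}
\nabla\Phi-\bk\in\cS^{1/2-\kappa},\qquad(\p_t+\p_\sigma+U\cdot\nabla)\Phi\in\cS^{1/2-\kappa}.
\end{equation}
Since $\p_r\omega=-\Omega G\cdot\bk_\parallel$, we also have
\begin{equation}\label{frozen}
\bk=k_*\big(\varsigma e_r+N^\perp+O(1/L)\big),\qquad\p_s\bk=O(k_*/\ell),\qquad\varsigma:=\pm(\varsigma_0+s/\ell).
\end{equation}
Write $[\varsigma]=(1+\varsigma^2)^{1/2}$ and define the envelope
\[
\cE(s)=\exp\int_0^s\Big(\frac{\lambda_*}{[\varsigma]}-k_*^2[\varsigma]^2\Big)ds' .
\]
The integrand vanishes at $s=0$ and has slope $\asymp-\Omega_*/\ell$. Hence $-\log\cE\asymp L(s/\ell)^2$. In particular, $\cE$ is smaller than every power of $q$ for $|s|\ge\ell/2$.

The class $\cW^\alpha$ of \emph{waves} consists of the real sums $\sum_\gamma\sum_{0<|n|\le n_0}a_{\gamma,n}e^{in\Phi_\gamma}$ whose smooth amplitudes $a_{\gamma,n}(r,z,t,\sigma)$ vanish outside the support of $\gamma$ and satisfy, uniformly in $\gamma$,
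\[
|\bar\p^ja_{\gamma,n}|\le C_j\eps^\alpha L^{C_j}\zeta^{1/2}\cE .
\]
We call a wave a \emph{pulse with source} $F\in\cW^\alpha$ if each of its amplitudes solves
\begin{equation}\label{amp}
\p_sa+\mathsf Ma+n^2|\bk|^2a+in\pi\bk=F_{\gamma,n},\qquad\bk\cdot a=0,
\end{equation}
where $\mathsf Ma=\Omega(-2a_\theta,(2-G_1)a_r,-G_2a_r)$. The pressure amplitude is determined by $in\pi|\bk|^2=\bk\cdot(F_{\gamma,n}-\mathsf Ma)+\p_s\bk\cdot a$. So a pulse in $\cW^\alpha$ has a pressure in $\cW^{\alpha+1/2}$.

\begin{lemma}[Existence of pulses]\label{pulses}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Every $F\in\cW^\alpha$ is the source of a pulse in $\cW^\alpha$ which uses the same labels.
\item There is a pulse $w_0\in\cW^{1/2}$ without source such that $\av{w_{0,r}w_{0,\parallel}}=R$.
\item If $R'\in\cM^{\alpha+1/2}$ is independent of $\sigma$, there is a pulse $w'\in\cW^\alpha$ without source such that $\av{w_{0,r}w'_\parallel+w'_rw_{0,\parallel}}=R'$.
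\end{enumerate}
The pulses in (b) and (c) do not use the spare labels.
\end{lemma}

\begin{proof}
The plane orthogonal to $\varsigma e_r+N^\perp$ has the orthonormal basis $e=(e_r-\varsigma N^\perp)/[\varsigma]$, $N$. In this basis, the compression of $-\mathsf M_*$ is
\[
\frac{\Omega_*}{[\varsigma]}\begin{pmatrix}0&2N_1\\|G_*|-2N_1&0\end{pmatrix}.
\]
Its eigenvectors are $e+c_0N$ and $e-c_0N$, with eigenvalues $\lambda_*/[\varsigma]$ and $-\lambda_*/[\varsigma]$. Use their projections as a basis of $\bk^\perp$, with coordinates $x=(x_1,x_2)$. By \eqref{frozen}, the homogeneous equation \eqref{amp} becomes
\[
\p_sx=\Big(\frac{\lambda_*}{[\varsigma]}\operatorname{diag}(1,-1)-n^2|\bk|^2+O(1/\ell)\Big)x,\qquad|\bk|^2=k_*^2[\varsigma]^2+O(1/\ell).
\]
For $n\ne0$, its propagator from $s'$ to $s\ge s'$ is therefore bounded by $C\cE(s)/\cE(s')$.

For (a), solve with zero data at $s=-\ell$ and use Duhamel's formula. Derivatives are estimated inductively by differentiating the equation, and each costs a power of $L$. Finally, multiply by a cutoff in $s/\ell$ which equals $1$ on $[-\frac12,\frac12]$. This creates only a flat error.

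Next take $n=1$, no source, and $x(-\ell)=(\cE(-\ell),0)$. The ratio $\varrho=x_2/x_1$ solves $\p_s\varrho=-2\lambda_*\varrho/[\varsigma]+O(1/\ell)(1+\varrho^2)$. Hence $\varrho=O(1/L)$ and $x_1\asymp\cE$. Let $a_\gamma$ be this real solution, cut off as before, and let $H_\gamma=\frac12\av{a_{\gamma,r}a_{\gamma,\parallel}}$. Then $H_\gamma$ has order $0$ on the cell and $|H_\gamma|\ge L^{-C}$. Its direction is within $O(\varsigma_0^{-2})+o(1)$ of that of $c_0N\mp N^\perp$.

Condition \eqref{cone} says that $c_0|\hat R\cdot N^\perp|<\hat R\cdot N$, and it holds with a uniform margin. For large $\varsigma_0$ and small $q_0$ we can thus write, on each cell,
\[
R=y_+H_++y_-H_-,\qquad y_\pm\in\cM^1,\quad y_\pm\ge\eps\zeta L^{-C}.
\]
Likewise $R'=y'_+H_++y'_-H_-$, where $y'_\pm\in\cM^{\alpha+1/2}$ may have any sign. Since the labels have disjoint supports, (b) and (c) hold with
\[
w_0=\sum\chi\sqrt{y_\gamma}\,a_\gamma\cos\Phi_\gamma,\qquad w'=\sum\chi\frac{y'_\gamma}{2\sqrt{y_\gamma}}\,a_\gamma\cos\Phi_\gamma .\qedhere
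\]
\end{proof}

To a pulse $w$ we associate the divergence-free wave
\[
\hat w=\curl\sum\frac{i\bk\times a_{\gamma,n}}{n|\bk|^2}e^{in\Phi_\gamma}.
\]

\begin{lemma}[Errors]\label{errors}
Let $w\in\cW^\alpha$ be a pulse with source $F\in\cW^\alpha$ and pressure $\pi$, and let $u=U+v$ with $v\in\cS^{1-\kappa}$. Then $\hat w-w$ and
\[
(\p_t+\p_\sigma-\Delta)\hat w+u\cdot\nabla\hat w+\hat w\cdot\nabla u+\nabla\pi-F
\]
belong to $\cW^{\alpha+1/2-\kappa}$. If $w\in\cW^\alpha$ and $w'\in\cW^{\alpha'}$ are divergence free, then $w\cdot\nabla w'$ is the sum of a wave in $\cW^{\alpha+\alpha'-\kappa}$ and the divergence of an axisymmetric tensor in $\cM^{\alpha+\alpha'}$.
\end{lemma}

\begin{proof}
A spatial derivative lowers the order by $\frac12$ when it falls on the phase, and by at most $\kappa$ otherwise. This gives the claim on $\hat w-w$. It also shows that the viscous term and $\nabla\pi$ agree with the corresponding terms of \eqref{amp} up to order $\alpha+\frac12-\kappa$. Transport of the phase is controlled by \eqref{eikonal}. Transport of the amplitude gives $\p_sa$. The rotation of the frame and $a\cdot\nabla U$ give $\mathsf Ma$. The remainders in these last terms gain at least $1-\kappa$. The terms with $v$ gain at least $(1-\kappa)-\frac12$.

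In a product of waves, only equal labels interact. If $w$ is divergence free, then $in\nabla\Phi\cdot a_{\gamma,n}=-\div a_{\gamma,n}$ has order $\alpha-\kappa$. So $w\cdot\nabla$ costs only $\kappa$, even on the phase. The zeroth harmonic is the divergence of the $\theta$-average of $w'\otimes w$.
\end{proof}

For a symmetric axisymmetric tensor $T\in\cM^\alpha$, we have $\div T\in\cM^{\alpha-\kappa}$. Since $\av{D_rf}=\p_r\av f$, we also have
\begin{equation}\label{tensor}
\av{\div T}\in\cM^\alpha,\qquad\av{\div T}_\parallel-\Div\av{T_{r\parallel}}\in\cM^{\alpha+1}.
\end{equation}

\subsection{The iteration}
We say that $(u,p)$ has \emph{accuracy} $\rho$ if the following holds. The velocity is $u=U+v+w$, with $v\in\cS^{1-\kappa}$ and $w\in w_0+\cW^{3/4}$ both divergence free. The residual is
\[
\cN(u,p)=F+E,\qquad F\in\cW^{1/2+\rho},\quad E\in\cM^{1+\rho}.
\]
Finally, there are functions $\mathsf J,\mathsf S\in\cS^{1+\rho}$ of $(z,t)$ such that
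\begin{equation}\label{defects}
\int_0^\infty r^2\av{E_\theta}\,dr=\p_z\mathsf J,\qquad\int_0^\infty r\av{E_z}\,dr=\p_z\mathsf S .
\end{equation}
Every velocity increment $u'$ below decays rapidly in $X$ and satisfies $\int r^2\av{u'_\theta}\,dr=\int r\av{u'_z}\,dr=0$. By the conservation form of the equations, \eqref{defects} is then preserved if we add to $\mathsf J$ and $\mathsf S$ the increments of
\begin{equation}\label{update}
\int r^2\av{u_\theta u_z}\,dr\qquad\text{and}\qquad\int r\av{u_z^2+p}\,dr .
\end{equation}

\begin{proposition}\label{iteration}
For each $\rho\in\{\frac14,\frac24,\frac34,\dots\}$ there is a pair of accuracy $\rho$. Consecutive pairs differ by waves and elements of $\cM$ of order at least $\frac12+\rho$.
\end{proposition}

\begin{proof}
We first improve the accuracy from $\rho\ge\frac14$ to $\rho+\frac14$. The letters $F,E,\mathsf J,\mathsf S$ always denote current values.

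\textbf{1. The wave residual.} Add $\hat w'$ and its pressure, where $w'\in\cW^{1/2+\rho}$ is a pulse with source $-F$. By Lemma~\ref{errors} and \eqref{tensor},
\begin{equation}\label{after1}
F\in\cW^{1+\rho-\kappa},\qquad E\in\cM^{1+\rho-\kappa},\qquad\av E\in\cM^{1+\rho},\qquad\mathsf J,\mathsf S\in\cS^{1+\rho}.
\end{equation}

\textbf{2. The averaged stress.} The integrals in \eqref{defects} have order $2+\rho$. Remove them with a bump function in $\mathcal P$ and integrate in $r$. This gives $R'\in\cM^{1+\rho}$ with $\av E_\parallel+\Div R'\in\cM^{2+\rho}$. Add $\hat w'$ and its pressure, with $w'$ from Lemma~\ref{pulses}(c). Since $w-w_0\in\cW^{3/4}$, the flux $\av{w_rw_\parallel}$ changes by $R'$ up to $\cM^{5/4+\rho}$. So \eqref{after1} still holds, and in addition
\begin{equation}\label{after2}
\av E_\parallel\in\cM^{5/4+\rho}.
\end{equation}

\textbf{3. The fast axisymmetric residual.} Consider an axisymmetric increment with swirl $v'_\theta$, meridional part $(v'_r,v'_z)=r^{-1}(-\p_z\psi',D_r\psi')$ and pressure $p'$. Suppose that $v'_\parallel,\psi',p'\in\cM^\alpha$ with $\alpha\ge1-\kappa$. Then $v'_r\in\cM^{\alpha+1}$. The increment changes $F$ by an element of $\cW^\alpha$, and it changes $E$ by
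\begin{equation}\label{meanchange}
(D_rp'-2\Omega v'_\theta,\ \p_\sigma v'_\theta,\ \p_\sigma v'_z)+\cM^{\alpha+1-2\kappa}.
\end{equation}
Indeed, each omitted term contains $\p_t$, $\p_z$, the viscosity, $U_r$, $v'_r$, or an extra factor $v$ or $v'$. With $\tilde E=E-\av E$, take
\[
v'_\theta=-\p_\sigma^{-1}\tilde E_\theta,\qquad\psi'=-\mathsf I(r\p_\sigma^{-1}\tilde E_z),\qquad p'=\mathsf I(2\Omega v'_\theta-\tilde E_r).
\]
Here $\alpha=1+\rho-\kappa$. By \eqref{fastinverse}, this cancels $\tilde E$ up to $\cM^{2+\rho-3\kappa}\subset\cM^{5/4+\rho}$. The increments have zero average, so $\mathsf J$ and $\mathsf S$ change only at order $2+\rho-2\kappa$.

\textbf{4. The radial residual and the moments.} By Proposition~\ref{profile}(iv), there is a variation $(rv'_\theta,v'_z)$ of $(\Gamma,W)$ of order $1+\rho$, supported in $\mathcal P$ and independent of $\sigma$, whose linearized moments are
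\[
\Big(0,\ 0,\ -\mathsf J,\ -\mathsf S-\int y\av{E_r}\,dr,\ \int\av{E_r}\,dr\Big).
\]
Put $\psi'=\int_0^rrv'_z\,dr$ and $p'=\int_0^r(2\Omega v'_\theta-\av{E_r})\,dr$. The first and the last moment ensure that $\psi',p'\in\cM^{1+\rho}$. By \eqref{meanchange}, this increment cancels $\av{E_r}$. Since $\int rp'\,dr=-\int y\,\p_rp'\,dr$, the third and fourth moments cancel $\mathsf J$ and $\mathsf S$ in \eqref{update}, up to order $2+\rho-\kappa$. Now $F\in\cW^{1+\rho-\kappa}$ and $E\in\cM^{5/4+\rho}$, so the accuracy is $\rho+\frac14$.

\textbf{5. Initialization.} The residual of $(U,P)$ satisfies \eqref{defects} with $\mathsf J=\mathsf S=0$, by \eqref{leading} and Proposition~\ref{profile}(ii). Take the difference of the two solutions in Lemma~\ref{core}, multiply it by a cutoff in $X$ which equals $1$ near $[0,X_a]$ and vanishes beyond $2X_a$, and add it to $(\Gamma,\psi,P)$. Restore $\int\Gamma\,dy$ with a bump function in $\mathcal P$. These changes have order $2$.

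The new pair is an exact solution for $X\le X_a$. Near $X_a$ and near infinity it differs from an exact solution by terms in $\cM^0$, with radial velocity in $\cM^1$. Subtracting the two equations shows that every term of its residual carries the weight $\zeta$. By \eqref{leading} and $P_y=\Omega^2$, the residual is thus $-\Div R$ up to $\cM^2$, and $\mathsf J,\mathsf S\in\cS^2$.

Now add $\hat w_0$ and its pressure. Lemmas~\ref{pulses} and~\ref{errors} give \eqref{after1} and \eqref{after2} with $\rho=0$. Steps 3 and 4 then give accuracy $\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{refined}(A)]
Each increment in Proposition~\ref{iteration} is the sum of an axisymmetric swirl and a curl. We sum them as in Borel's lemma. Multiply the swirl, the potential and the pressure of the $i$-th increment by a cutoff $\vartheta(q/\delta_i)$, where $\vartheta=1$ near $0$. These cutoffs are bounded in $\cS^0$. Evaluate at $\sigma=t+r^\beta$. A Cartesian derivative then costs a power $q^{-C}$, with $C$ independent of $i$. So if $\delta_i\to0$ fast enough, the $i$-th increment has, for large $i$, derivatives of order $j\le i$ bounded by $2^{-i}\eps^{i/8}q^{-Cj}(1+X)^{-i}$. The same holds for the $\bar\p$-derivatives of its axisymmetric part, without the factor $q^{-Cj}$. For small $q$ the sum differs from each iterate only by such a tail. Hence its residual is flat, and its axisymmetric part is $U+v$ with $v\in\cS^{1-\kappa}$.

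Near the axis the sum is the exact core. As $q\to0$ with $r$ bounded below, it agrees to infinite order with the exterior solution. It is therefore smooth away from the origin, and its residual extends smoothly by zero to $\{q=0\}$. Multiply the total swirl, potential and pressure by an axisymmetric cutoff which equals $1$ near the origin of space-time and has small support. This defines $\bar u$ and $\bar p$. By construction,
\[
|\bar u|\les(q+y)^{-1/2-h},\qquad|\nabla\bar u|+|\bar p|\les(q+y)^{-1-2h},
\]
and each derivative is bounded by a power of $1/q\le1/|t|$. In the core, $\bar u_\theta\asymp q^{-1/2-h}$ at $X=X_a/2$. Since $q\ge|z|^{2/(1-2h)}$, dominated convergence gives $\bar u\in C_tL^2_x$. Finally, $\iint|\nabla\bar u|^2\les\iint_{q<1}q^{-1-4h}\,dz\,dt<\infty$, because $1+4h<\frac32-h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{refined}(B)]
Take a point with $z=0$, $t=3\tau/2$ and $X\in\mathcal P$, and a cell with $\chi\gtrsim1$ at this point. Let $\gamma$ be its spare label. On the support of $\gamma$ we have $\bar u=U+v$ with $v\in\cS^{1-\kappa}$. Start from the pulse $\chi a_\gamma\cos\Phi_\gamma\in\cW^0$, and apply Lemmas~\ref{errors} and~\ref{pulses}(a) repeatedly. Each round gains $\frac12-\kappa$ in the residual.

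For any $N$, we obtain a smooth divergence-free $w$, compactly supported in $\R^3\times(\tau,2\tau)$, which solves \eqref{lin} with $b=0$ up to an error $O(\tau^N)$ in $L^\infty_tL^2_x$. During one period of $\sigma$, the function $\chi$ changes by $o(1)$ and $s$ passes through $0$. Hence $\sup|w|\ge1$ and $|\nabla w|\le\tau^{-C}$ for small $\tau$, with $C$ independent of $N$. So $\sup_t\|w(t)\|_{L^2}\ge\tau^{C'}$, with $C'$ independent of $N$. Duhamel's formula gives (B).
\end{proof}

\section{Linear instability: from transient growth to a solution with zero datum}\label{sec:linear}

This section uses only parts (A) and (B) of Theorem~\ref{refined}. We write $\|\cdot\|$ for the $L^2$ norm and the associated operator norm. We say that a smooth field \emph{vanishes to infinite order} if all its space-time derivatives are $O(t^N)$ in $L^2$ as $t\to0^+$, for every $N$.

\begin{proposition}[Linear non-uniqueness]\label{linear}
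There exist $T>0$ and divergence-free fields $b,w$ on $\R^3\times(0,T]$, vanishing to infinite order, such that $b$ is supported in $B_6$, $w\not\equiv0$, and \eqref{lin} holds.
\end{proposition}

Let $D\phi$ denote the symmetric gradient. For divergence-free fields,
\begin{equation}\label{dual}
\langle\bB_vw,\phi\rangle=2\int v\cdot(D\phi)w\,dx,\qquad\bB_v^*\phi=2\bP\big((D\phi)v\big).
\end{equation}
If $|b|\le1$, the bound $|\bar u|\les t^{-3/4}$ and the energy estimate give, for solutions of \eqref{lin},
\begin{equation}\label{crude}
\|w(t)\|\le\exp\Big(C\int_s^t\varrho^{-3/2}\,d\varrho\Big)\|w(s)\| .
\end{equation}
In particular, after a small time $\tau$, the norm at most doubles on intervals of length $\tau^2$.

Fix a non-zero divergence-free $w_*\in C_c^\infty$ with $\sup_{B_1}|\nabla w_*|\ge\|w_*\|$. A \emph{run} is a solution of \eqref{lin} starting from $w(t_0)=w_*$ at some $t_0>0$, where $b$ is smooth, divergence free, supported in $B_5$, and $\|b\|_{C^{10}}\le1$. Put $\mm(t)=\sup_{[t_0,t]}\|w\|$. The $H^5$ energy estimate, interpolation and (A) give $\frac d{dt}\|w\|_{H^5}^2+t^{-2}\|w\|_{H^5}^2\le t^{-C}\|w\|^2$ for small $t$. Hence there is $K$, the same for all runs, such that for small $t$
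\begin{equation}\label{reg}
\|w(t)\|_{H^5}+\|\nabla w(t)\|_{L^\infty}\le t^{-K}\mm(t).
\end{equation}
We call a time $\tau$ \emph{good} if $b$ vanishes near $\tau$ and $\sup_{B_1}|\nabla w(\tau)|\ge\mm(\tau)$.

\begin{lemma}[One amplification]\label{step}
For each $k\ge10$ there is $T_k>0$ with the following property. A run given up to a good time $\tau\le T_k$ can be continued up to a good time $\tau'\in[\tau+\tau^2,2\tau]$ so that
\[
\|b\|_{C^k(\R^3\times[\tau,\tau'])}\le\tau^k,\qquad\mm(\tau')\ge\mm(\tau)/\tau .
\]
\end{lemma}

The field $b$ will consist of four short kicks. The first makes $w$ emit a potential flow. The second turns this flow into a wave packet far from the support of $\bar u$, where it survives until the amplification begins. The last two reverse this procedure and deliver the packet to the amplified direction.

\begin{proof}
Normalize $\mm(\tau)=1$. Let $N$ be a large integer, to be chosen in terms of $k$. We call a quantity \emph{polynomial} if it is bounded by $\tau^{-C}$ for small $\tau$, with $C$ independent of $N$.

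\textbf{1. The amplified direction.} By (B) and \eqref{crude}, there are times $s<s_*\le2\tau$ in the grid $\tau+\tau^2\mathbb N_0$ with $\|\bS(s_*,s)\|\ge\tau^{-N}$. Take $s_*$ minimal. Then
\begin{equation}\label{upper}
\|\bS(t',t)\|\le8\tau^{-N}\qquad(\tau\le t\le t'\le s_*).
\end{equation}
Choose $\phi_*$ with $\|\phi_*\|\le2\tau^N$ such that $\phi(t)=\bS(s_*,t)^*\phi_*$ satisfies $\sup_{[\tau,s_*]}\|\phi\|=1$. Then $\|\phi\|\le4\tau^N$ on the last grid interval, and $\|\phi\|\ge\frac12$ at some time in $[\tau+\tau^2,s_*]$. By \eqref{dual} and the $L^2$ bound on $\bar u$, we have $-\frac d{dt}\|\phi\|\le C\sup_{B_1}|D\phi|$. Hence
\[
|D\phi(x_\phi,s_\phi)|\ge1\qquad\text{for some }x_\phi\in\overline{B_1},\quad s_\phi\in[\tau+\tau^2,s_*-\tau^2].
\]
By parabolic smoothing, $\|\phi(t)\|_{H^5}$ is polynomial for $t\le s_*-\tau^2/2$. Since $\tau$ is good, there is also $x_w\in\overline{B_1}$ with $|\nabla w(x_w,\tau)|\ge1$.

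\textbf{2. The first and the last kick.} Let $\rho$ be a mollifier whose radius is a high fixed power of $\tau$. For unit vectors $c,c'$, set
\[
\beta_1=\curl\big(c\,\rho(\cdot-x_w)\big),\qquad\beta_4=\curl\big(c'\rho(\cdot-x_\phi)\big).
\]
Outside $B_2$ we have $\bB_{\beta_1}w(\tau)=\nabla H_1$ and $\bB^*_{\beta_4}\phi(s_\phi)=\nabla H_4$, with $H_1,H_4$ harmonic. Let $\mathsf G$ be the fundamental solution of $\Delta$. Integrating the curl by parts, we find, with all derivatives on $\{|x|\ge3\}$,
\begin{align*}
H_1&=2\epsilon_{ijl}\,c_i\,\p_jw_m(x_w,\tau)\,\p_m\p_l\mathsf G(\cdot-x_w)+o(1),\\
H_4&=-2\epsilon_{ijl}\,c'_i\,(D\phi)_{jm}(x_\phi,s_\phi)\,\p_m\p_l\mathsf G(\cdot-x_\phi)+d\cdot\nabla\mathsf G(\cdot-x_\phi)+o(1)
\end{align*}
for some vector $d$.

Suppose that $M$ is a traceless matrix such that $MH$ is symmetric for every symmetric traceless $H$. Testing with diagonal $H$ shows that $M$ is diagonal in every orthonormal basis, so $M=0$. The Hessians of $\mathsf G$ span the symmetric traceless matrices. We can therefore choose $c$ and $c'$ so that both quadrupole terms have size $\gtrsim1$.

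Divide $\beta_1$ and $\beta_4$ by the sizes of the full multipoles. Then $H_1,H_4$ are within $o(1)$ of a fixed compact family of non-zero decaying harmonic functions on $\{|x|>2\}$. No iterated directional derivative of such a function vanishes identically. By analyticity, the product $\p_1H\,\p_2^2H'$ of two of them does not vanish identically on the shell $\{4<|x|<5\}$. By compactness, we can choose a bump function $\vartheta$ in this shell, from a fixed finite set, such that
\begin{equation}\label{coupling}
\Big|\int\vartheta^2\,\p_1H_1\,\p_2^2H_4\,dx\Big|\gtrsim1 .
\end{equation}

\textbf{3. The response to all four kicks.} With $\lambda=\tau^{-1/4}$, let
\[
\beta_2=\lambda^{-1}\curl\big(\vartheta\cos(\lambda x_1)e_3\big),\qquad\beta_3=\lambda^{-1}\curl\big(\vartheta\sin(\lambda x_1)e_3\big).
\]
Let $\mu\le\tau^{K+3}$ be a sufficiently high fixed power of $\tau$. Let $\theta_1,\dots,\theta_4\ge0$ be bump functions of time, with integral $1$, width $\asymp\mu$, and disjoint supports in this order. The first two are supported in the window $(\tau,\tau+\mu)$, and the last two in the window $(s_\phi,s_\phi+\mu)$. For $\delta\in\mathbb C^4$, continue $w$ to a solution $w^\delta$ with
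\[
b=\sum_{i=1}^4\delta_i\theta_i(t)\beta_i(x),\qquad\text{and put}\qquad F(\delta)=\int w^\delta(s_*)\cdot\phi_*\,dx .
\]
The function $F$ is entire. By Duhamel's formula, $\p_{\delta_1}\p_{\delta_2}\p_{\delta_3}\p_{\delta_4}F(0)$ is the average, with weight $\prod\theta_i(t_i)$, of
\begin{equation}\label{four}
\big\langle\bB_{\beta_3}\bS(t_3,t_2)\bB_{\beta_2}V,\ V'\big\rangle,
\end{equation}
where
\[
V=\bS(t_2,t_1)\bB_{\beta_1}w^0(t_1),\qquad V'=\bS(t_4,t_3)^*\bB_{\beta_4}^*\phi(t_4).
\]
By the polynomial Sobolev bounds and the choice of $\mu$, these fields differ from $\bB_{\beta_1}w(\tau)$ and $\bB^*_{\beta_4}\phi(s_\phi)$ by $o(1)$ in $L^2$. Their curls solve heat equations (backward in time for $V'$) with polynomial data and sources supported in $B_2$. So the curls are exponentially small outside $B_3$. Elliptic estimates give $V=\nabla H_1+o(1)$ and $V'=\nabla H_4+o(1)$ on the shell, with all derivatives.

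It follows that $Z=\bB_{\beta_2}V$ is the Leray projection of a wave packet of frequency $\lambda$ supported in the shell, and
\[
Z=-\lambda V_1\vartheta\cos(\lambda x_1)e_2+O_{L^2}(1).
\]
The kernel of $e^{t\Delta}\bP$ is smooth away from the origin, uniformly in $t$. By non-stationary phase, $e^{t\Delta}Z=O(\tau^\infty)$ in $C^1(B_1)$. Duhamel's formula and \eqref{upper} now give, in $L^2$,
\[
\bS(t_3,t_2)Z=e^{(t_3-t_2)\Delta}Z+O(\tau^\infty)=Z+O(\tau\lambda^3).
\]
By \eqref{dual}, the expression \eqref{four} equals $\lambda\big(\int\vartheta^2\,\p_1H_1\,\p_2^2H_4+o(1)\big)$. So \eqref{coupling} yields
\begin{equation}\label{mixed}
|\p_{\delta_1}\p_{\delta_2}\p_{\delta_3}\p_{\delta_4}F(0)|\ge1 .
\end{equation}

\textbf{4. Choice of the amplitudes.} There are integers $C_0<C_k$, independent of $N$, such that $|\delta_i|\le\tau^{C_0}$ implies $|b|\le1$, and $|\delta_i|\le\tau^{C_k}$ implies $\|b\|_{C^k}\le\tau^k$. On the larger polydisc, $|F|\le32\tau^{-N}$. To see this, use \eqref{crude} on the two windows and \eqref{upper} between them, and then pair with $\phi(s_\phi+\mu)$.

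Let $n=N+4C_k$. By Cauchy's estimate, $F$ differs from its Taylor polynomial of degree $n$ by $O_n(\tau^{4C_k+1})$ on the real cube $\{|\delta_i|\le\tau^{C_k}\}$. Rescale this cube to unit size. All norms on polynomials of degree $n$ are equivalent, so \eqref{mixed} gives a real $\delta$ in the cube with $|F(\delta)|\ge c_n\tau^{4C_k}$. We fix this $\delta$ and choose $N\ge4C_k+K+2$. For small $\tau$,
\[
\mm(s_*)\ge|F(\delta)|/\|\phi_*\|\ge\tau^{-K-1}.
\]

\textbf{5. The next good time.} By \eqref{dual}, $\frac d{dt}\|w\|\le C\sup_{B_1}|\nabla w|+C\|w\|$. Integrate this from $\tau$. The last term contributes $o(\mm(s_*))$, and so do the two windows, by \eqref{reg}. Hence there is $\tau'\le s_*$ outside the closed windows with
\[
\sup_{B_1}|\nabla w(\tau')|\ge\mm(s_*).
\]
This time is good. By \eqref{reg}, $\mm(\tau')\ge\tau^K\mm(s_*)\ge1/\tau$, and by \eqref{crude}, $\tau'\ge\tau+\tau^2$. We stop the run at $\tau'$.
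\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
We may assume that $T_k$ decreases to $0$. The initial time $t_0<T_{10}$ of a run is good. Apply Lemma~\ref{step} repeatedly, each time with the largest permitted $k$. This gives good times $t_0<t_1<\dots<t_J$, where $t_J$ is the first one larger than $T_{10}$. Continue with $b=0$ up to $T=2T_{10}$, and divide $w$ by $\mm(t_J)$.

If $t\in[t_{j-1},t_j]$, then $t_{j+i}\le2^{i+1}t$ and $\mm(t)\le t_j\cdots t_{J-1}$. Therefore
\[
\|w(t)\|\le(2^Nt)^N\qquad\text{whenever }2^Nt\le T_{10}.
\]
Also, each derivative of $b$ is $O(t^N)$ for all $N$, uniformly in $t_0$. Here we use that the kicks after any fixed positive time are bounded in every $C^k$.

Now let $t_0\to0$. By parabolic regularity, a subsequence converges locally smoothly to a solution $(b,w)$ of \eqref{lin} on $(0,T]$, and both fields vanish to infinite order. The limit is non-zero, because $\sup_{B_1}|\nabla w(t_J)|\ge1$ and $t_J\in[T_{10},T]$ for every run.
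\end{proof}

\section{Nonlinear instability}\label{sec:nonlinear}

\begin{proof}[Proof of Theorem~\ref{refined}(C)]
Take $b,w$ from Proposition~\ref{linear} and extend them by zero to $t\le0$. We have $w\cdot\nabla w=\curl w\times w+\nabla|w|^2/2$. Hence both fields $u^0_\pm=\bar u+b\pm w$ solve \eqref{NS} for $t\ne0$ with the force
\[
\cN(\bar u+b,\bar p)+\curl w\times w .
\]
This force is smooth across $t=0$, by (A) and the vanishing of $b$ and $w$ to infinite order. It remains to make its support compact.

Let $\vartheta\in C_c^\infty(\R^3)$ equal $1$ on $B_7$, and set
\[
f=\cN(\bar u+b,\bar p)+\vartheta\curl w\times w,\qquad g=(1-\vartheta)\curl w\times w .
\]
The field $\curl w$ solves the heat equation with zero datum and a bounded source supported in $B_6$. So every derivative of $g$ is $O(e^{-1/(8t)})$ in $L^2$. We seek $u_\pm=u^0_\pm+v$, where
\[
v(t)=-\int_0^te^{(t-s)\Delta}\bP\big[g+\div(u^0_\pm\otimes v+v\otimes u^0_\pm+v\otimes v)\big]\,ds .
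\]
Use the norm $\sup_{0<t\le T'}e^{1/(8t)}\|v(t)\|_{L^2\cap L^\infty}$. The operator $e^{t\Delta}\bP\div$ has norm $O(t^{-1/2})$ on $L^2$ and on $L^\infty$. Moreover $|u^0_\pm|\les t^{-3/4}$, and for small $t$
\[
\int_0^t(t-s)^{-1/2}s^{-3/4}e^{-1/(8s)}\,ds\les t^{1/4}e^{-1/(8t)} .
\]
So for small $T'$ the right-hand side is a contraction of the unit ball. By parabolic regularity, the fixed point vanishes to infinite order. Thus $u_\pm-\bar u$ is smooth up to time $T'$. We cut off $f$ smoothly between $T'$ and $T$.

The fields $u_\pm$ belong to $C_tL^2_x\cap L^2_tH^1_x$. For $t\ne0$ they are classical solutions in every $H^k$, and their pressures lie in $L^{3/2}_{\rm loc}$ of space-time by the Calder\'on--Zygmund estimate. The equations and both energy equalities hold on either side of $t=0$. They extend across $t=0$ by continuity in $L^2$.

Finally, suppose that $u_+=u_-$ on some interval $(0,T'')$. Then $\|w(s)\|\les e^{-1/(8s)}$ there. By \eqref{crude}, $\|w(t)\|\le e^{C/\sqrt s}\|w(s)\|\to0$ as $s\to0^+$, for every $t\in(0,T]$. This contradicts $w\not\equiv0$. So (C) holds with $T'$ in place of $T$.
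\end{proof}

\begin{corollary}\label{continuum}
For the force in Theorem~\ref{main} there is a continuum of suitable Leray--Hopf solutions with zero initial velocity.
\end{corollary}

\begin{proof}
We use a connectedness argument of Kneser type, with the singular time at $0$. Choose $\phi\in C_c^\infty(\R^3\times(0,T))$ such that $\Lambda(u)=\iint u\cdot\phi$ satisfies $\Lambda(u_-)<\Lambda(u_+)$, and let $a$ lie strictly between these values. For small $s>0$, solve Leray's regularized system from time $s$, with datum on the segment from $u_-(s)$ to $u_+(s)$. The value of $\Lambda$ depends continuously on the datum. By weak--strong uniqueness, its values at the endpoints tend to $\Lambda(u_\pm)$ as the regularization is removed. So $a$ is attained, and in the limit we obtain a suitable solution on $(s,T)$ with $\Lambda=a$. Extend it by $u_+$ to $t<s$. Its jump at time $s$ tends to zero in $L^2$ as $s\to0$. The usual compactness argument then gives a suitable Leray--Hopf solution on $(-1,T)$ with zero datum and $\Lambda=a$.
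\end{proof}

\end{document}
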